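\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\def\E{\operatorname{\mathbb{E}}}
\def\Var{\operatorname{Var}}
\def\Stab{\operatorname{Stab}}
\def\calC{\mathcal{C}}
\def\calI{\mathcal{I}}
\def\Ftwo{\mathbb{F}_2}
\let\eps=\varepsilon

\begin{document}

\title{Nearly optimal pseudorandom generators for read-$k$ DNFs and polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct an explicit pseudorandom generator for read-$k$ DNFs and CNFs on $n$
variables with error $\eps$ and seed length $O(\ell\log(k\ell)\log^2\ell)$, where
$\ell=\log(kn/\eps)$. For polylogarithmic $k$ and polynomially small error, this is
optimal up to a factor $(\log\log n)^3$. Earlier generators needed order $\log^2 n$
bits for such error, even when $k=2$. The result follows from a black-box reduction
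of read-$k$ tests to tests with $(k\ell)^{O(1)}$ terms. We also obtain improved
generators for read-$k$ polynomials over $\Ftwo$ and for read-$k$ formulas of bounded depth.
\end{abstract}

\section{Introduction}

A random vector $Y\in\{0,1\}^n$ is said to \emph{$\eps$-fool} a function
$f:\{0,1\}^n\to\mathbb{R}$ if
\[
   |\E f(Y)-\E f(U)|\le\eps,
\]
where $U$ always denotes a uniform vector independent of everything else. We call $Y$ an
\emph{explicit generator with seed length $s$} if it is computed from $s$ uniform bits in
time polynomial in $n$ and $s$.

Our subject is the seed length needed for formulas and polynomials in which every variable
occurs at most $k$ times. For read-once DNFs, Gopalan, Meka, Reingold, Trevisan and
Vadhan~\cite{GMRTV} achieved the nearly optimal length $\widetilde O(\log(n/\eps))$.
This was extended to read-once formulas of constant depth in~\cite{DHH19} and to read-once
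polynomials over $\Ftwo$ in~\cite{MRT,Lee,DHH20}; see~\cite{HH} for a survey.
One result of this line, which we will use, is the following.

\begin{thm}[Lee \cite{Lee}]\label{T:Lee}
Let $\lambda\ge\log n$ and $\lambda\ge2$. There is an explicit generator with seed length
$O(\lambda\log^2\lambda)$ that $2^{-\lambda}$-fools every product of $\{-1,1\}$-valued
functions of disjoint sets of at most $\lambda$ variables.
\end{thm}

The same generator works for $\{0,1\}$-valued factors, since their product is an average of
products of $\{-1,1\}$-valued ones.

It has remained open whether seed length $\widetilde O(\log(n/\eps))$ is possible once
variables may occur twice. For read-$k$ DNFs with $m$ terms, Klivans, Lee and
Wan~\cite{KLW} obtained $O_k(\log n+\log m\log(1/\eps))$, and Servedio and Tan~\cite{ST19}
obtained $\operatorname{poly}(k,\log(1/\eps))\log m+O(\log n)$. Neither is better than
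$\log^2 n$ when $m$ and $1/\eps$ are powers of $n$. For read-$k$ polynomials, B{\l}asiok,
Ivanov, Jin, Lee, Servedio and Viola~\cite{BIJLSV} obtained
$\operatorname{poly}(k,\log(n/\eps))$. We settle the question for both classes.

A \emph{term} is a conjunction of literals on a nonempty set of distinct variables. This set
is its \emph{support}, and the size of the support is its \emph{width}.
Given terms $T_1,\ldots,T_m$ and $c\in\{0,\pm1\}$, we call
\[
   c\prod_{j=1}^m(1-T_j)\qquad\text{and}\qquad c\prod_{j=1}^m(1-2T_j)
\]
a \emph{CNF test} and a \emph{polynomial test}, respectively. In a polynomial test we require
that the terms are distinct and that no variable occurs with both signs. Thus the nonzero
polynomial tests are the functions $(-1)^{P(x\oplus y)}$, where $P$ is a polynomial over
$\Ftwo$ and $y$ is fixed. The \emph{size} of a test is $m$, and its \emph{width} is the
largest width of a term. It is \emph{read-$k$} if each variable occurs in at most $k$ terms,
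in which case $m\le kn$.

Throughout, logarithms are to base $2$, and
\[
   n\ge2,\qquad k\ge1,\qquad 0<\eps\le\tfrac12,\qquad \ell=\lceil\log(kn/\eps)\rceil .
\]

\begin{thm}\label{T:main}
There is an absolute constant $C$ with the following property. Let $\calC$ be the class of
CNF tests or the class of polynomial tests on $n$ variables. Suppose that an explicit
generator with seed length $s$ fools all tests in $\calC$ of size at most $(k\ell)^C$ with
error $2^{-C\ell}$. Then there is an explicit generator with seed length
\[
    O\bigl((s+\ell\log k+\ell\log^2\ell)\log\ell\bigr)
\]
that $\eps$-fools all read-$k$ tests in $\calC$.
\end{thm}

The main observation is that a random restriction breaks a read-$k$ test into small tests on
disjoint sets of variables. This is the shattering phenomenon that Beck~\cite{Beck} and
Alon~\cite{Alon} used in algorithms for the local lemma. We combine it with the method of
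iterated restrictions~\cite{AW,GMRTV}.

Section~\ref{S:applications} derives the generators for DNFs, polynomials and formulas of
bounded depth. Theorem~\ref{T:main} itself is proved in Section~\ref{S:proof}.

\section{Some applications}\label{S:applications}

We identify a set $A\subseteq[n]$ with its indicator vector and write
\[
    f_{A,y}(z)=f\bigl(y\oplus(z\wedge A)\bigr).
\]
Both classes of tests are closed under shifts $x\mapsto x\oplus y$ and under fixing
variables. To fix variables, we delete falsified terms, absorb satisfied terms into $c$ and,
in a polynomial test, cancel pairs of equal terms. None of these steps increases the size,
the width of a term, or the number of occurrences of a variable. A term that is not
falsified is said to \emph{survive}.

A random string is \emph{$\delta$-biased} if it $\delta$-fools every character
$(-1)^{\sum_{i\in S}x_i}$. Such a string of length $N$ can be generated with seed length
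$O(\log(N/\delta))$; see~\cite{NN}. It also $\delta$-fools every term, because the absolute
values of the Fourier coefficients of a term sum to $1$.

The next lemma allows us to ignore very wide terms.

\begin{lemma}\label{L:truncate}
Let $f$ be a test of size $m$, and obtain $f'$ by deleting its terms of width greater than an
integer $\lambda$. If $Y$ $\eta$-fools $f'$ and all terms of width $\lambda$, then it fools
$f$ with error $\eta+2m(2^{1-\lambda}+\eta)$.
\end{lemma}
\begin{proof}
Each deleted term implies a term of width $\lambda$. It therefore holds with probability at
most $2^{-\lambda}$ under $U$ and at most $2^{-\lambda}+\eta$ under $Y$. We have $f=f'$ when
no deleted term holds, and $|f-f'|\le2$ always.
\end{proof}

\subsection{DNFs and CNFs}

\begin{thm}\label{T:DNF}
There is an explicit generator with seed length $O(\ell\log(k\ell)\log^2\ell)$ that
$\eps$-fools all read-$k$ DNFs and CNFs on $n$ variables.
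\end{thm}
\begin{proof}
By the result of De, Etesami, Trevisan and Tulsiani~\cite{DETT}, as sharpened by
Tal~\cite{Tal}, CNFs with $m$ clauses are $\delta$-fooled by an explicit generator with seed
length
\begin{equation}\label{eq:Tal}
    O\bigl(\log n+\log m\,\log(m/\delta)\log\log m\bigr).
\end{equation}
For $m=(k\ell)^C$ and $\delta=2^{-C\ell}$ this is $O(\ell\log(k\ell)\log\ell)$.
Apply Theorem~\ref{T:main}, and take complements to pass to DNFs.
\end{proof}

For $k=(\log n)^{O(1)}$ and $\eps=n^{-\Theta(1)}$, the seed length is
$O(\log n\,(\log\log n)^3)$, whereas $\Omega(\log n)$ bits are needed just to fool single
terms. At the other extreme, every DNF with $m$ terms is read-$m$, and for $m\ge n$ we
recover~\eqref{eq:Tal} up to a factor $O(\log^2\ell)$. A substantially better dependence on
$k$ would therefore improve on~\eqref{eq:Tal} for arbitrary DNFs.

\subsection{Polynomials over $\Ftwo$}

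\begin{thm}\label{T:poly}
There are explicit generators that $\eps$-fool all read-$k$ polynomial tests on $n$
variables with seed lengths
\[
   \text{\rm(a)}\quad O(k\,\ell\log^2\ell),\qquad\qquad
   \text{\rm(b)}\quad 2^{O(\sqrt{\log(k\ell)})}\,\ell .
\]
The generator in {\rm(a)} also $\eps$-fools all read-$k$ CNF tests.
\end{thm}

For fixed $k$, part (a) matches the bound of~\cite{Lee} for read-once polynomials.
The dependence on $k$ in part (b) matches the dependence on the number of monomials in the
generator of Servedio and Tan~\cite{ST22} for sparse polynomials.

Call a random pair $(A,Y)$ \emph{$(p,\lambda)$-regular} if
\[
    \Pr(S\subseteq A,\ Y_R=y)\le 4p^{|S|}2^{-|R|}
\]
for all disjoint $S,R\subseteq[n]$ with $|S|+|R|\le2\lambda$ and all $y\in\{0,1\}^R$.

\begin{lemma}\label{L:sparse}
Let $f$ be a read-$k$ test of width at most $\lambda$, and let $(A,Y)$ be
$(p,\lambda)$-regular with $p\le1/(16k)$. Except with probability $5n2^{-\lambda/4}$, the
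function $f_{A,Y}$ is a product of tests on disjoint sets of fewer than $\lambda$ variables.
\end{lemma}
\begin{proof}
Fix the variables outside $A$ according to $Y$, and join two elements of $A$ if they lie in
a common surviving term. We explore the component of a given $v\in A$. Start with $R=\{v\}$
and a queue holding the terms that contain $v$. At each step, remove the first term from the
queue. Let $V$ be its support, and put $S=(V\setminus R)\cap A$.
If the term does not survive or $S=\emptyset$, record ``skip''. Otherwise record $S$, add
$V$ to $R$, and append to the queue, in a fixed order, the at most $k|S|$ terms meeting $S$.
Stop when $|R|\ge\lambda$ or the queue is empty. If we stop with $|R|<\lambda$, then $R$
contains the component of $v$.

The sequence of records determines the whole run. Give a skip weight $1$, and give a record
$S$ weight $p^{|S|}2^{|S|-u}$, where $u=|V\setminus R|$ at that step. The record $S$ requires
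$S\subseteq A$ and prescribes $Y$ on the other $u-|S|$ new variables. Since $|R|<2\lambda$
throughout, a run has probability at most $4$ times the product of its weights.

Now multiply the weight of each record $S$ by $(6/5)^u$. We claim that, from a state with
$t$ terms in the queue, the total weight of all continuations is at most $2^{t/k}$. This is
clear for a final state. For any other state, backward induction bounds the total by
$2^{(t-1)/k}$ times
\[
   1+\bigl(\tfrac65\bigr)^u\Bigl(\bigl(\tfrac12+2p\bigr)^u-2^{-u}\Bigr)
   \le 1+\tfrac{12}{5}\,p\,u\bigl(\tfrac34\bigr)^{u-1}
   \le 1+\frac{0.3}{k}\le 2^{1/k}.
\]
Here we used $\frac12+2p\le\frac58$ and $u(3/4)^{u-1}\le2$. This proves the claim.

Initially $t\le k$, and a run ending with $|R|\ge\lambda$ has $\sum u\ge\lambda-1$. Such runs
thus have total probability at most $8p\,(5/6)^{\lambda-1}\le5\cdot2^{-\lambda/4}$, where the
extra factor $p$ comes from the requirement $v\in A$. It remains to sum over $v$.
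\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:poly}]
We use the partition construction of Lyu~\cite{Lyu}. Let $q$ be a power of $2$. Read a
$q^{-2\lambda}$-biased string of length $n\log q$ as a map $[n]\to[q]$, and let
$A_1,\ldots,A_q$ be its fibres. Let $Y$ be $2^{-2\lambda}$-biased and let $X_1,\ldots,X_q$ be
copies of a generator $X$, with all these choices independent. Define
\[
    G=Y\oplus(X_1\wedge A_1)\oplus\cdots\oplus(X_q\wedge A_q).
\]
This vector is $2^{-2\lambda}$-biased, so it fools terms with that error.

Replace $X_1,\ldots,X_q$ by uniform vectors one at a time, ending with a uniform output. At
step $a$, let $Y'$ be the sum of all summands other than $X_a\wedge A_a$. Conditionally on
the partition, $Y'$ is $2^{-2\lambda}$-biased, so $(A_a,Y')$ is $(1/q,\lambda)$-regular.
Suppose that, for every $(1/q,\lambda)$-regular pair $(A,Y')$, the generator $X$ $\eta$-fools
$f_{A,Y'}$ except with probability $\theta$. Then
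\begin{equation}\label{eq:hybrid}
    |\E f(G)-\E f(U)|\le q(\eta+2\theta).
\end{equation}

For (a), take $\lambda=100\ell$ and $16k\le q<32k$, and take $X$ from Theorem~\ref{T:Lee}.
By Lemma~\ref{L:sparse} and~\eqref{eq:hybrid}, read-$k$ tests of width at most $\lambda$ are
fooled with error $32k(2^{-\lambda}+10n2^{-\lambda/4})\le2^{-10\ell}$.
By Lemma~\ref{L:truncate}, the error for arbitrary width is at most
$7kn2^{-10\ell}\le\eps$. The seed length is $O(k\ell\log^2\ell)$.

For (b), by Theorem~\ref{T:main} it suffices to fool polynomial tests of size at most
$m=(k\ell)^C$ with error $2^{-C\ell}$ and seed length $2^{O(b)}\ell$, where
$b=\lceil\sqrt{\log m}\,\rceil$. The theorem of~\cite{ST22} does not cover such small $m$, so
we give a short argument based on the same reduction to low degree.

Take $1/p=q=2^{b+3}$. Let $f$ have size at most $m$ and width at most $\lambda$, and let
$(A,Y')$ be $(p,\lambda)$-regular. Start from $R=\emptyset$. While $|R|<\lambda$ and some
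surviving term has more than $b$ variables in $A\setminus R$, add its support to $R$.
Record the term and the set $S$ of these variables. As in Lemma~\ref{L:sparse}, give this
step weight $p^{|S|}2^{|S|-u}$, where $u$ is the number of variables added. After
multiplication by $(4/3)^u$, the weights of all possible next steps sum to at most
\[
    m\,(4p)^b\max_u\,\bigl(\tfrac14+\tfrac12\bigr)^u\bigl(\tfrac43\bigr)^u
    =m\,2^{-b(b+1)}\le\tfrac12 .
\]
Hence $|R|$ reaches $\lambda$ with probability at most $\theta=4(3/4)^\lambda$.

If it does not, then every assignment to $R$ turns $f_{A,Y'}$ into a polynomial test of width
at most $b$. Expanding the indicators of these assignments in characters, we write
$f_{A,Y'}$ as a linear combination of functions $(-1)^P$ with $\deg P\le b$, whose
coefficients have total absolute value at most $2^\lambda$. Viola~\cite{Viola} showed that
such functions can be $\delta$-fooled with seed length $O(b\log n+b2^b\log(1/\delta))$.
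Let $X$ be his generator with $\delta=2^{-2\lambda}$, so that~\eqref{eq:hybrid} holds with
$\eta=2^{-\lambda}$. Since $\log(qm)=O(\ell)$, Lemma~\ref{L:truncate} gives error
$2^{-C\ell}$ for all widths when $\lambda$ is a large constant multiple of $\ell$.
The seed length is $2^{O(b)}\ell$, as required.
\end{proof}

\subsection{Formulas of bounded depth}

Consider formulas with AND and OR gates of unbounded fan-in and literals at the leaves.
Such a formula is read-$k$ if each variable labels at most $k$ leaves. For fixed $k$ and
depth $d$, the generator of Lyu~\cite{Lyu} for general circuits has seed length
$O(\log^{d-1}n\,\log(n/\eps)\log\log n)$. We improve this by almost a factor of $\log n$ at
polynomially small error, and by almost $\log^2n$ at constant error.

\begin{thm}\label{T:depth}
Fix $k\ge1$ and $d\ge3$, and let $\lambda=\log^{d-2}n\,\log(2/\eps)$. There is an explicit
generator with seed length $O(\lambda\log^2\lambda)$ that $\eps$-fools all read-$k$ formulas
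of depth $d$ on $n$ variables.
\end{thm}
\begin{proof}
We use Finner's inequality~\cite{Finner}: if $\phi_1,\ldots,\phi_m$ are nonnegative functions
of independent variables, and each variable affects at most $k$ of them, then
$\E\prod_a\phi_a\le\prod_a(\E\phi_a^k)^{1/k}$.

Up to complementation, the formula is $F=\prod_{a=1}^m(1-F_a)$, where $m\le kn$ and each
$F_a$ is a literal or a formula of depth at most $d-1$ with an AND gate on top. A product of
distinct $F_a$ is then a read-$k$ formula of depth at most $d-1$. Let $e_j$ be the $j$th
elementary symmetric polynomial in $F_1,\ldots,F_m$. Put $\pi=\sum_a\E F_a(U)$ and
$\pi_0=k\ln(1/\eps)$.

Suppose $\pi\le\pi_0+1$. Under $U$, we have
$2^j\E e_j\le\E\prod_a(1+2F_a)\le\exp(3^k\pi)$, so $\E e_j\le\eps$ for some
$j=O_k(\log(1/\eps))$ that does not depend on $F$. The Bonferroni inequalities give
$|F-\sum_{i<j}(-1)^ie_i|\le e_j$. Therefore a generator that fools read-$k$ formulas of depth
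$d-1$ with error $\eps(kn+1)^{-j}$ fools $F$ with error $3\eps$.

If $\pi>\pi_0+1$, delete factors to get $F'\ge F$ with $\pi_0\le\pi\le\pi_0+1$. Then
$\E F'(U)\le e^{-\pi_0/k}=\eps$, so both expectations of $F$ lie in $[0,4\eps]$.

Thus lowering the depth by one multiplies the logarithm of the inverse error by
$O_k(\log n)$. After $d-2$ steps we apply Theorem~\ref{T:poly}(a).
\end{proof}

For $d=3$ and constant error, the seed length is $O(\log n\,(\log\log n)^2)$. Our argument
does not give $\widetilde O(\log(n/\eps))$ for all depths and errors, and we leave this open.

\section{Proof of Theorem \ref{T:main}}\label{S:proof}

The generator has $O(\log\ell)$ rounds. Each round fixes all but a small constant fraction
of the variables and halves the width of almost every term. To show that a round preserves
the expectation, we treat the unfixed variables as uniform and divide them into two sets.
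The first set breaks the test into small factors, and averaging over the second damps the
terms of high order in the expansion of their product. As in the read-once
case~\cite{MRT,Lee}, tests with very many narrow terms are handled separately.

\subsection{Parameters and random sets}

Put
\[
    L=100\ell,\qquad w_0=\lceil\log(32kL)\rceil,\qquad \rho=2^{-26}.
\]
Then $L\ge200$, $kn\le2^{L/100}$ and $w_0\le L$. Let $K$ be a large integer constant, chosen
after all other constants, and take $C=100K$. In this section all tests belong to $\calC$,
and $Y$ denotes the generator assumed in the theorem. Thus
\begin{equation}\label{eq:base}
    \text{$Y$ fools all tests of size at most $(kL)^K$ with error $2^{-KL}$.}
\end{equation}
In particular, $Y$ fools every term with this error.

For $p=2^{-a}$ with $a\ge1$, cut a $p^{KL}$-biased string of length $an$ into $n$ blocks, and
let $A$ be the set of indices of its all-zero blocks. We call $A$ a \emph{$p$-set}. It has
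seed length $O(aL)$, and $|\Pr(S\subseteq A)-p^{|S|}|\le p^{KL}$ for every $S$. By
inclusion--exclusion, for $S\subseteq R$ and $|R|\le KL/2$,
\begin{equation}\label{eq:pset}
    \Pr(A\cap R=S)\le p^{|S|}(1-p)^{|R\setminus S|}+2^{|R|}p^{KL}
    \le 2p^{|S|}(1-p)^{|R\setminus S|}.
\end{equation}
All generators and random sets below are sampled independently.

Call a test \emph{heavy} if, for some integer $w\ge w_0$, it has more than $2^{11w}$ terms of
width at most $w$. Otherwise call it \emph{light}. Both properties are invariant under shifts.

\subsection{Products of small tests}

The next lemma is in the spirit of the ``bounded independence plus noise'' results
of~\cite{HLV,FK}. We adapt the decomposition of Forbes and Kelley~\cite{FK}, truncating by
the product of the variances of the factors in place of the Fourier degree.

\begin{lemma}\label{L:product}
Fix a constant $K_0$, and let $K$ be sufficiently large in terms of $K_0$. Let $f$ be a
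product of tests of size at most $(kL)^{K_0}$ on disjoint sets of variables, and let $A$ be a
$\rho$-set. Then $Y\oplus(U\wedge A)$ fools $f$ with error $4n2^{-L}$.
\end{lemma}
\begin{proof}
For a function $g$, write $\E g=\E g(U)$, and define
\[
    \widetilde g(x)=\E_U\, g\bigl(x\oplus(U\wedge A)\bigr),\qquad
    \Stab(g)=\sum_{S\subseteq[n]}(1-\rho)^{|S|}\,\widehat g(S)^2 .
\]
Both operations are multiplicative on functions of disjoint sets of variables.

Discard constant factors, so that $f=f_1\cdots f_r$ with $r\le n$. Each $f_i$ takes two
values, which differ by $1$ or $2$. Let $\mu_i\le\frac12$ be the probability of the rarer
value, and let $g_i=f_i-\E f_i$. The small-set expansion
inequality~\cite[Section 9.5]{OD} states that an indicator $h$ of mean $\mu$ satisfies
$\Stab(h)\le\mu^{2/(2-\rho)}$. With $\gamma=\rho/(2-\rho)$, we therefore have
\begin{equation}\label{eq:stab}
    \Stab(g_i)\le4\mu_i^{1+\gamma},\qquad
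    \Stab(f_i)\le1-\rho\Var f_i\le1-\rho\mu_i/2 .
\end{equation}

Put $\varLambda=4L/\rho$, and assume first that $\sum_i\mu_i\le\varLambda+1$. Choose a
constant $K_1$ such that $\tau=2^{-K_1L}$ satisfies
$\tau^\gamma e^{4(\varLambda+1)}\le2^{-2L}$. For $I\subseteq[r]$ write
$\mu_I=\prod_{i\in I}\mu_i$ and $g_I=\prod_{i\in I}g_i$. Define
\[
   \calI_0=\{I:\mu_I\ge\tau\},\qquad
   \calI_i=\{I\notin\calI_0:\ \max I=i,\ I\setminus\{i\}\in\calI_0\}\quad(1\le i\le r).
\]
Every set outside $\calI_0$ has exactly one initial segment in
$\calI_1\cup\cdots\cup\calI_r$. Expanding $\prod_i(\E f_i+g_i)$ and grouping by this segment
gives
\begin{equation}\label{eq:FK}
    f=P_0+\sum_{i=1}^rP_i\,f_{i+1}\cdots f_r,
\end{equation}
where
\[
    P_0=\sum_{I\in\calI_0}g_I\prod_{j\in[r]\setminus I}\E f_j,\qquad
    P_i=\sum_{I\in\calI_i}g_I\prod_{j\in[i]\setminus I}\E f_j .
\]
The functions $g_I$ have disjoint Fourier supports. Hence $P_0$ is part of the Fourier
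expansion of $f$, and $P_i$ is part of that of $f_1\cdots f_i$. In particular,
$\E P_i^2\le1$ for all $i\ge0$. For $i\ge1$, we get from~\eqref{eq:stab} that
\begin{equation}\label{eq:tail}
    \Stab(P_i)\le\sum_{I\in\calI_i}4^{|I|}\mu_I^{1+\gamma}
    \le\tau^\gamma\prod_j(1+4\mu_j)\le2^{-2L}.
\end{equation}

Next we pass from $U$ to $Y$. We have
$|\calI_i|\le|\calI_0|\le\tau^{-1}\prod_j(1+\mu_j)=2^{O(L)}$, and all sets in these families
have at most $K_1L+1$ elements. For fixed $A$, the function $\widetilde P_i$ is an average of
restrictions of $P_i$. A product of two tests obtained from $f$ by deleting terms and fixing
variables is again a test. Therefore $\widetilde P_i$ and $\widetilde P_i^{\,2}$ are linear
combinations of tests of size at most $2(K_1L+1)(kL)^{K_0}$, with coefficients of total
absolute value $2^{O(L)}$. The implied constant does not depend on $K$. By~\eqref{eq:base},
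$Y$ fools both functions with error $2^{-2L}$ if $K$ is large.

By~\eqref{eq:pset}, $\Pr(S\cap A=\emptyset)\le2(1-\rho)^{|S|}+2(1-\rho)^{KL/2}$ for every $S$.
Consequently, for large $K$ and all $i\ge0$,
\begin{equation}\label{eq:second}
   \E\widetilde P_i(Y)^2\le\sum_S\widehat{P_i}(S)^2\Pr(S\cap A=\emptyset)+2^{-2L}
   \le2\Stab(P_i)+2^{1-2L}.
\end{equation}
Together with~\eqref{eq:tail}, this gives $\E|\widetilde P_i(Y)|\le2^{1-L}$ for $i\ge1$.
The functions $P_i$ and $f_{i+1}\cdots f_r$ have disjoint variables, and the latter is
bounded by $1$. Thus~\eqref{eq:FK} implies
\begin{equation}\label{eq:close}
    \E\bigl|\widetilde f(Y)-\widetilde P_0(Y)\bigr|\le2n2^{-L}.
\end{equation}
Since $\E\widetilde P_0(Y)$ is within $2^{-2L}$ of $\E P_0=\E f$, the lemma follows in this
case.

Finally, suppose $\sum_i\mu_i>\varLambda+1$. Choose a subproduct $f'$ for which this sum lies
in $[\varLambda,\varLambda+1]$, and apply the above to $f'$. By~\eqref{eq:stab},
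$\Stab(P_0)\le\Stab(f')\le e^{-\rho\varLambda/2}\le2^{-2L}$.
Now~\eqref{eq:second} and~\eqref{eq:close} give
\[
   \E|\widetilde f(Y)|\le\E|\widetilde{f'}(Y)|\le2(n+1)2^{-L},
\]
while $|\E f|\le|\E f'|\le\Stab(f')^{1/2}\le2^{-L}$. The error is at most
$(2n+3)2^{-L}\le4n2^{-L}$.
\end{proof}

\subsection{Light tests}

Let $A=A'\cup A''$ be the union of two independent $\rho$-sets. We show that fixing the
variables outside $A$ according to $Y$ preserves the expectation of a light test and makes
its terms narrower.

\begin{lemma}\label{L:preserve}
The vector $Y\oplus(U\wedge A)$ fools every light read-$k$ test $f$ of width at most $L$ with
error $8kn2^{-L}$.
\end{lemma}
\begin{proof}
Reveal $A'$ and the coordinates of $Y\oplus(U\wedge A)$ in $A'$. Given $A'$, these
coordinates are uniform and independent of $Y$ and $A''$. Let $f^*$ be the resulting
restriction of $f$.

Call two terms of $f$ adjacent if their supports meet. A term meets at most $D=kL$ terms,
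counting itself. Put $W=6w_0/\rho$ and $t=\lceil L/w_0\rceil$, and call a term \emph{wide} if
its width exceeds $W$. Given $t$ wide terms with disjoint supports, choose $W$ variables from
each to form a set $R$. Since $|R|\le12L/\rho$, the bound~\eqref{eq:pset} applies. All $t$
terms survive with probability at most
\[
    \E\,2^{-|A'\cap R|}\le2(1-\rho/2)^{tW}\le2\cdot2^{-3w_0t}.
\]

A connected set of at least $tD$ terms contains $t$ terms with disjoint supports that form a
connected set in the square of the adjacency graph. Indeed, start with any term and keep
adding a term at distance exactly $2$ from those already chosen. This is possible until
every term of the set meets a chosen one. The square graph has at most $kn$ vertices and
maximum degree at most $D^2$, so it has at most $kn(eD^2)^t\le kn2^{2w_0t}$ connected sets of
size $t$. Hence, except with probability $2kn2^{-L}$, every connected set of surviving wide
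terms has fewer than $tD$ members.

As $f$ is light, at most $2^{11W}$ terms are not wide, and each of them is adjacent to at
most $D$ components of the surviving wide terms. So every component of the set of all
surviving terms has size at most $2^{11W}(1+tD^2)\le(kL)^{K_0}$, for an absolute constant
$K_0$. Different components have disjoint variables. Lemma~\ref{L:product}, applied to $f^*$
and $A''$, now shows that the conditional expectation of $f$ is within $4n2^{-L}$ of
$\E f^*(U)$. The average of $\E f^*(U)$ is $\E f(U)$, and the exceptional event contributes
at most $4kn2^{-L}$ to the error.
\end{proof}

Call a test \emph{$(w,b)$-narrow} if all but at most $b$ of its terms have width at most $w$.

\begin{lemma}\label{L:narrow}
Let $w_0\le w\le L$, and let $f$ be a light read-$k$ test that is $(2w,b)$-narrow. Except
with probability $4\cdot2^{-L}$, the test $f_{A,y}$ is $(w,b+2kL)$-narrow for all $y$.
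\end{lemma}
\begin{proof}
Consider the $w$-subsets of the supports of the terms of width at most $2w$. There are at
most $2^{22w}\cdot2^{2w}$ of them. Put $t=\lceil L/w\rceil$. By~\eqref{eq:pset}, a given set
of $tw\le2L$ variables lies in $A$ with probability at most $4(2\rho)^{tw}$. So $A$ contains
$t$ disjoint subsets from our list with probability at most
\[
    2^{24tw}\cdot4\cdot2^{-25tw}\le4\cdot2^{-L}.
\]
Otherwise a maximal disjoint family of listed subsets of $A$ covers at most $2L$ variables.
Every term of width at most $2w$ with at least $w$ variables in $A$ contains a covered
variable. There are at most $2kL$ such terms.
\end{proof}

\subsection{Heavy tests}

We need the following fact, due to Karpinski and Luby~\cite{KL}.

\begin{lemma}\label{L:KL}
If a multilinear polynomial $Q$ over $\Ftwo$ has at most $m$ monomials, one of which is the
constant $1$, then $\Pr(Q(U)=1)\ge1/m$.
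\end{lemma}
\begin{proof}
Use induction on the number of variables, writing $Q=Q_0+x_1Q_1$. If $Q_1(0)=0$, then both
restrictions of $x_1$ satisfy the hypothesis. Otherwise $Q_0$ and $Q_1$ both have constant
term $1$. One of them has at most $m/2$ monomials, and so equals $1$ with probability at
least $2/m$. Whenever it does, $Q=1$ for at least one value of $x_1$.
\end{proof}

Let $p$ be the power of $2$ with $1/(32k)<p\le1/(16k)$. Let $B$ be a $p$-set, let $X$ be the
generator of Theorem~\ref{T:Lee} with $\lambda=L$, and define
\[
     H=Y\oplus(X\wedge B).
\]
Its seed length is $s+O(L\log k+L\log^2L)$.

\begin{lemma}\label{L:heavy}
The vector $H$ fools every heavy read-$k$ test $f$ of width at most $L$ with error
$11n2^{-L/4}$.
\end{lemma}
\begin{proof}
The pair $(B,Y)$ is $(p,L)$-regular by~\eqref{eq:base} and~\eqref{eq:pset}. By
Lemma~\ref{L:sparse} and Theorem~\ref{T:Lee}, replacing $H$ with $H'=Y\oplus(U\wedge B)$
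changes the expectation of $f$ by at most $2^{-L}+10n2^{-L/4}$. It suffices to prove that
\begin{equation}\label{eq:small}
    |\E f(H')|\le2^{1-L}.
\end{equation}
Indeed, a uniform $Y$ also satisfies~\eqref{eq:base}, so the same bound then holds for
$|\E f(U)|$.

Let $w$ be as in the definition of a heavy test. Then $w\le L$, since $f$ has at most $kn$
terms. Let $\varGamma(i)$ be the union of the supports containing $i$. At least $2^{11w}/k$
variables lie in terms of width at most $w$, and each $\varGamma(i)$ meets $\varGamma(i')$
for at most $(kL)^2$ values of $i'$. We can therefore choose a set $J$ of $N=2^{8w}$ such
variables for which the sets $\varGamma(i)$ are disjoint. We now define indicators $Z_i$ and
numbers $\nu_i\ge2^{-3w}$, for $i\in J$, such that
\begin{equation}\label{eq:Z}
    |\E f(H')|\le\Pr\Bigl(\sum_{i\in J}Z_i=0\Bigr),\qquad
    \Bigl|\E\prod_{i\in I}Z_i-\prod_{i\in I}\nu_i\Bigr|\le2^{1-KL}
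\end{equation}
for all $I\subseteq J$ with $|I|\le2L$.

For a CNF test, choose a term $T$ of width at most $w$ containing $i$, and put $Z_i=T(H')$
and $\nu_i=\E T(U)$. The first part of~\eqref{eq:Z} is clear. The second holds because, given
$B$ and $U$, the product $\prod_{i\in I}Z_i$ is a single term in $Y$.

For a polynomial test, take the terms containing $i$, remove the literal on $i$ from each,
and let $D_i\in\{0,1\}$ be their sum modulo $2$. Flipping $x_i$ multiplies $f(x)$ by
$(-1)^{D_i(x)}$. Put
\[
    Z_i=\mathbf{1}(i\in B)\,D_i(H'),\qquad \nu_i=p\,\E D_i(U).
\]
No $D_i$ depends on a variable in $J$. Given $B$, $Y$ and the coordinates of $U$ outside $J$,
the value $f(H')$ is thus a constant times $\prod_{i\in J}(-1)^{Z_iU_i}$. This proves the
first part of~\eqref{eq:Z}. The functions $D_i$ have disjoint variables, and
$\prod_{i\in I}D_i=\prod_{i\in I}\frac12(1-(-1)^{D_i})$ is an average of polynomial tests of
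size at most $2kL$. The second part follows by conditioning on $B$ and $U$,
applying~\eqref{eq:base}, and using $|\Pr(I\subseteq B)-p^{|I|}|\le2^{-KL}$.

To bound $\nu_i$ in this case, shift so that all terms are monomials. Then $D_i$ has at most
$k$ distinct monomials, one of them with a support $R$ of size less than $w$. The sum of
$D_i$ over all assignments to $R$ is a polynomial with at most $k$ monomials and constant
term $1$. Whenever it equals $1$, so does $D_i$ for some assignment to $R$.
Lemma~\ref{L:KL} gives $\nu_i\ge p2^{-w}/k\ge2^{-3w}$.

It remains to apply the moment method. Let $t=\lceil L/w\rceil$, so that $t\le L$ and
$L\le tw\le2L$. If the $Z_i$ were independent with means $\nu_i$, only tuples with at most
$t$ distinct indices would contribute to the $2t$-th moment of $\sum_i(Z_i-\nu_i)$. The
moment would then be at most $\binom Nt t^{2t}\le(etN)^t$. By~\eqref{eq:Z}, the true moment
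exceeds this by at most $2^{1-KL}(2N)^{2t}$. Since $\sum_i\nu_i\ge N2^{-3w}$ and $et\le2^w$,
Markov's inequality yields
\[
   \Pr\Bigl(\sum_{i\in J}Z_i=0\Bigr)\le\bigl(et\,2^{-2w}\bigr)^t+2^{1-KL+8tw}\le2^{1-L}
\]
for $K\ge18$. This proves~\eqref{eq:small}.
\end{proof}

\subsection{From one round to the generator}

Let $r$ be the least nonnegative integer with $2^rw_0\ge L$, so $r\le\log L$. Take
independent copies $H_j$, $Y_j$ and $A_j$ of $H$, $Y$ and $A=A'\cup A''$, and define
\[
    G_0=H_0\oplus Y_0,\qquad
    G_j=H_j\oplus Y_j\oplus(G_{j-1}\wedge A_j)\quad(1\le j\le r).
\]
The generator $G_r$ is explicit, and its seed length is
$O((s+L\log k+L\log^2L)\log L)$, as claimed.

Put $\eta=11kn2^{-L/4}$. We prove by induction on $j$ that $G_j$ fools, with error
$(j+1)\eta$, every read-$k$ test $f$ of width at most $L$ that is
$(2^jw_0,\,2kL(r-j))$-narrow.

If $f$ is heavy, condition on everything except $H_j$ and apply Lemma~\ref{L:heavy} to the
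resulting shift of $f$. If $f$ is light, condition on $H_j$ and absorb it into $f$. For
$j=0$, the size of $f$ is then at most $2^{11w_0}+2kLr\le(kL)^K$, and~\eqref{eq:base}
applies. For $j\ge1$, use Lemma~\ref{L:narrow} with $w=2^{j-1}w_0$. Except with probability
$4\cdot2^{-L}$, the test $f_{A_j,Y_j}$ satisfies the induction hypothesis for $G_{j-1}$.
Replacing $G_{j-1}$ with $U$ therefore changes the expectation by at most
$j\eta+8\cdot2^{-L}$. By Lemma~\ref{L:preserve}, the result is within $8kn2^{-L}$ of
$\E f(U)$. The total error is at most $(j+1)\eta$, which completes the induction.

Every test of width at most $L$ is $(2^rw_0,0)$-narrow. So $G_r$ fools all read-$k$ tests of
width at most $L$, and in particular all terms of width $L$, with error
$(r+1)\eta\le2^{-L/10}=2^{-10\ell}$. By Lemma~\ref{L:truncate}, it fools all read-$k$ tests
in $\calC$ with error $7kn2^{-10\ell}\le\eps$. This proves Theorem~\ref{T:main}.

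\end{document}
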